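\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Wh}{{\rm Wh}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hh}{\mathsf{H}}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}
\renewcommand{\refname}{Bibliography}

\begin{document}
\title{{\bf Automorphy of tensor products over totally real fields, and the conjectures of Ramanujan and Selberg}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tensor product of any two cuspidal automorphic representations of general linear groups over a totally real field is automorphic. No algebraicity, regularity or self-duality is assumed. We deduce the Ramanujan--Petersson conjecture for Maass forms, Selberg's eigenvalue conjecture, and the Ramanujan conjecture at the unramified places for all algebraic cuspidal representations over totally real and CM fields. On the way we obtain base change and automorphic induction along arbitrary extensions of totally real fields.
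\end{abstract}

\begin{quote}
\small \raggedleft {\it By indirections find directions out.}\\
``Hamlet'', William Shakespeare
\end{quote}

\section{Introduction}

Automorphy can be carried along a chain of congruences, provided that an Automorphy Lifting Theorem (A.L.T.) applies at each link. This method needs Galois representations with distinct Hodge--Tate weights, so it says nothing directly about a Maass form. Our plan is to apply it only to the forms by which one \emph{twists}, and to prove a converse theorem for which those twists are enough.\\

For general cusp forms, tensor products were known to be automorphic for $\GL_2\times\GL_2$ (Ramakrishnan \cite{Ram}) and $\GL_2\times\GL_3$ (Kim and Shahidi \cite{KS1}). For regular algebraic forms, Dieulefait \cite{D2} treated regular $m$-fold products of level one eigenforms. See also \cite{ADP} for $\GL_2\times\GL_n$, and Newton and Thorne \cite{NT} for symmetric powers. The Ramanujan conjecture is known for regular conjugate self-dual forms (see \cite{Car}), and for certain cohomological forms on $\GL_2$ over CM fields (see \cite{ACC}). Elsewhere there were only bounds, such as the exponent $7/64$ of Kim and Sarnak \cite{Kim}, \cite{BB} and those of \cite{LRS}. For recent work on such bounds see \cite{Rec}, which also cites an announcement on the holomorphy of Artin $L$-functions. We use nothing from it.\\

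Two difficulties stand in the way of our plan:\\
- we need non-solvable base change for regular forms of large rank, where no explicit chain of congruences is available;\\
- converse theorems such as \cite{CPS} need twists by \emph{all} cusp forms of smaller rank, while we control only conjugate self-dual forms of very regular weight.\\

For the first, we use chains protected by auxiliary supercuspidal primes. The primes go back to \cite{KW} and \cite{KLS}, and the chains are used as in \cite{D1}, \cite{D2}, \cite{ADP}. That all forms should be linked by such chains was conjectured, for Hilbert modular forms, in \cite{DP}. We do not construct the links. They exist because an integral self-adjoint idempotent has to be diagonal, an argument in the spirit of Mazur's proof that the Hecke algebra is connected \cite{Maz}.

For the second, we read the functional equations as an identity between two series on a unitary group, using the integrals of \cite{GPS}, \cite{BAS}. The identity is known only on the discrete series. We therefore test it on wave packets of high elliptic frequency, in the manner of \cite{NV}; they play the part of the highly ramified twists in \cite{CPS}. The two series are supported on two transversal families of rational planes, and this forces approximate automorphy, which turns out to be enough. For $\GL_2$, converse theorems obtained from a complete family of twists appear in \cite{BFL}.\\

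We need some language. A \emph{datum} of rank $n$ over a number field is a collection $\sigma=(\sigma_v)$ of $n$-dimensional Frobenius-semisimple Weil--Deligne representations (Weil group representations for $v\mid\infty$). Almost all of them must be unramified, with Frobenius eigenvalues satisfying $q_v^{-A}\le|\alpha|\le q_v^A$ for a fixed $A$. We identify an isobaric automorphic representation with its datum. Data can be tensored, restricted and induced.

We write $\sigma\approx\sigma'$ if the two agree at every finite place after forgetting the monodromy operator, and have the same infinitesimal character at every infinite place. We call $\sigma$ \emph{automorphic} if $\sigma\approx\Pi$ for an isobaric $\Pi$ which is unramified wherever $\sigma$ is.

Here are the main results.

\begin{teo}\label{tensor}
Let $F$ be totally real, and let $\pi$, $\pi'$ be cuspidal automorphic representations of $\GL_m(\A_F)$ and $\GL_{m'}(\A_F)$. Then $\pi\otimes\pi'$ is automorphic.
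\end{teo}

\begin{teo}\label{raman}
(a) Let $F$ be totally real or CM, and let $\pi$ be a unitary cuspidal representation of $\GL_m(\A_F)$. Suppose that $m\le4$, or that a twist of $\pi$ by a power of $|\det|$ is algebraic. Then $\pi_v$ is tempered at every finite place where it is unramified.

(b) Every Maass cusp form for a congruence subgroup of $\SL_2(\Z)$ has Laplace eigenvalue at least $1/4$.
\end{teo}

\begin{teo}\label{induc}
Let $K/F$ be any finite extension of totally real fields. The induction to $F$ of a cuspidal representation over $K$ is automorphic, and so is the restriction to $K$ of a cuspidal representation over $F$. Every irreducible Artin representation of $G_F$ which factors through a totally real or CM Galois extension is cuspidal automorphic.
\end{teo}

Remarks: The last statement includes the even icosahedral representations of $G_\Q$.

We do not prove in general that the cuspidal constituents in Theorem \ref{tensor} are unitary when $\pi,\pi'$ are. This is the only reason for the hypotheses in Theorem \ref{raman}(a).

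In Section 3 we use Mok's classification \cite{Mok}, for generic cuspidal representations of odd unitary groups. We quote it as published, so our theorems inherit any hypothesis that remains in the stabilization of the twisted trace formula on which it rests.

\section{In which regular forms are joined by chains of congruences}

From now on $F$ is totally real. We call $E=F(\sqrt{-d})$ \emph{admissible} if $d>3$ is a prime, $d\equiv3\pmod 4$, and $d$ is unramified in $F$. RACSDC means regular algebraic, conjugate self-dual and cuspidal. Such a $\pi$ has $p$-adic Galois representations $r(\pi)$, compatible with $\pi$ at all places, and it is tempered at all finite places (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car}). ``Steinberg'' allows an unramified twist.

\begin{prop}\label{bc}
Let $K/F$ be totally real, let $E$ be admissible with $d$ unramified in $K$, and let $N$ be an odd prime. Let $\Pi$ be RACSDC on $\GL_N$ over $E$, and supercuspidal at a place which splits completely in $KE$. Then $r(\Pi)|_{G_{KE}}$ comes from a RACSDC representation.
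\end{prop}

We list the A.L.T. that we need. In all of them $r$ and $r'$ are regular conjugate self-dual $p$-adic representations of rank $N$ of a CM field, with the same reduction, and $r'$ is automorphic. If $p$ is odd, the field does not contain $\zeta_p$. We call the reduction \emph{large} if $p>2(N+1)$ and it stays irreducible after adjoining $\zeta_p$.

\begin{itemize}
\item[(A1)] If the reduction is large and $r,r'$ are potentially diagonalizable at $p$ (for instance Fontaine--Laffaille), then $r$ is automorphic \cite[Theorem 4.2.1]{BLGGT}.
\item[(A2)] Suppose that the reduction is large and $r'$ is potentially diagonalizable. Take a finite set of places, split over the maximal real subfield, containing those above $p$ and all the ramification. Prescribe local lifts there, regular and potentially diagonalizable above $p$. Then some automorphic lift is unramified elsewhere and lies on the same local components \cite[Theorem 4.4.1]{BLGGT}.
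\item[(A3)] If the reduction is large, and $r,r'$ are potentially crystalline at $p$, generic away from $p$ and connect at every finite place, then $r$ is automorphic \cite[Theorem 2.3.1]{BLGGT}.
\item[(A4)] Suppose that $r$ is ordinary, $r'$ is ordinarily automorphic, and the residual image after adjoining $\zeta_p$ is adequate and contains a regular semisimple element. Then $r$ is automorphic. For $p$ odd see \cite[Theorem 9.1]{T1} with \cite[Corollary 7.3]{T2}. For $p=2$ see \cite[Theorem 5.7.14]{BCGP}; no residual oddness condition arises, as $N$ is odd.
\item[(A5)] Automorphy is insensitive to solvable CM extensions which preserve irreducibility \cite[Lemma 2.2.2]{BLGGT}.
\end{itemize}

Proof of Proposition \ref{bc}: Call a form over a CM extension $E'$ of $E$ \emph{good} if its Galois representation becomes automorphic over $KE'$. This does not depend on $p$, and is preserved by conjugating the coefficients. Let $\Pi^0$ be the base change to $E$ of $\Sym^{N-1}$ of the elliptic curve $X_0(11)$. It is good, by \cite{D1} and \cite{NT}.

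In Steps 1--3 we modify $\Pi$ and $\Pi^0$ simultaneously, using (A2). By (A1) and (A5) this never affects goodness. The primes used are big, are split in $\Q(\sqrt{-d})$, and give large reductions over $KE'$. For irreducible systems, largeness holds for a density one set of primes \cite[Proposition 5.3.2]{BLGGT}.\\

{\bf Step 1.} Both forms are irreducible over $KE$. Choose a prime $p_1$ as above. Compose $E$ with a solvable totally real extension, linearly disjoint from the residual representations, to get a field $E_1$ with these properties:
\begin{itemize}
\item $E_1/E_1^+$ is unramified at all finite places;
\item the bad places, those above $p_1$ and one further place are split over $E_1^+$, and at them both reductions and the mod $p_1$ cyclotomic character are trivial;
\item $KE_1$ has no nontrivial root of unity of odd order (once a fixed prime is made to split completely, only finitely many have to be avoided).
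\end{itemize}
By (A2) we may replace both forms by forms of weight $0$ which are Steinberg or unramified at each finite place, and Steinberg somewhere. Their Galois representations are now irreducible on every open subgroup.\\

{\bf Step 2.} Let $S$ be a finite set of primes containing those up to $2N^2$, those ramified in $KE_1$, and those below the Steinberg places. Adjoin $\sqrt{-\ell'}$ for a big prime $\ell'\equiv 3\pmod4$, such that $S$ splits in $\Q(\sqrt{-\ell'})$ and $\ell'$ splits in $\Q(\sqrt{-d})$. Add $\ell'$ to $S$.

Choose $p_2\notin S$. Let $\ell$ be a big prime which splits completely in the field cut out by both reductions and $\zeta_{p_2}$, and modulo which every prime of $S$ has highly divisible order. Such an $\ell$ exists by Chebotarev. Indeed, over any fixed number field, the Galois group of the $D^a$-th roots of the primes of $S$ has index bounded independently of $a$ in the full Kummer group. Put $E_2=E_1(\sqrt{-\ell'},\zeta_\ell+\zeta_\ell^{-1})$ and add $\ell$ to $S$.

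At each place $v$ of $E_2$ above $S$ we now have $q_v\equiv1\pmod{p_2}$, a Frobenius lift acts trivially on the reductions, and inertia acts unipotently. Such a representation has a Steinberg lift: put the monodromy in Jordan form and replace the zeros on the superdiagonal by $p_2$. So we may assume that both forms have weight $0$, are Steinberg at all places above $S$, and are unramified elsewhere. All these places are split over $E_2^+$, and $KE_2$ is unramified outside $S$.\\

{\bf Step 3.} Let $d_0$ exceed the index bound in \cite[Theorem 2.2]{KLS}. Let $M/\Q$ be a finite Galois extension containing, for each $p\in S$, all extensions of $KE_2(\zeta_p)$ of degree at most $d_0$ unramified outside $S$.

Fix a Steinberg place $v$. Choose a very big prime $t$ as above, modulo which the order of $q_v$ is divisible by a high power of $N$. Some power ${\rm Frob}_v^j$ is then trivial on $M$ and has mod $t$ cyclotomic character $\zeta$ of order $N$. In both reductions mod $t$ its eigenvalues are proportional to $1,\zeta,\dots,\zeta^{N-1}$.

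By Chebotarev there are arbitrarily big primes $q$, split completely in $M$, and places $\mathfrak q\mid q$ of $E_2$ with this Frobenius. At $\mathfrak q$ both reductions lift to representations induced from the unramified extension of degree $N$, with inertial type $\bigoplus_j\theta^{q^j}$. Here $\theta$ may be any character of $\mathbb F_{q^N}^\times$ of order $t$. We give both forms this supercuspidal type at $\mathfrak q$.

We choose $\theta$ so that the following holds.
\begin{itemize}
\item[($*$)] For a tame residual representation, the framed potentially crystalline deformation ring of weight $0$ and this type, with unramified coefficients, is a domain or zero.
\end{itemize}
By \cite[Theorem 7.3.2]{LLLM}, ($*$) holds if a certain nonzero polynomial $P$, depending only on $N$, does not vanish mod $q$ at the base $q$ digits of the exponent of $\theta$. We may take $P$ symmetric, and twisting lets us add one constant to all digits. For the exponent $a(q^N-1)/t$ the digits are congruent to $-a_j/t$, where the $a_j\in[1,t-1]$ are the residues of $a\zeta^j$.

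Since $N$ is prime, Weyl's criterion shows that as $t\to\infty$ the points $(a_j/t)_j$ equidistribute in the subtorus $\sum x_j=0$ of $(\mathbb R/\Z)^N$. So for big $t$ there are integers $a,c$ with $P\big((c-a_j/t)_j\big)\ne0$. We choose $q$ after them.

We perform this step twice, obtaining $(t_1,q_1,\theta_1)$ and $(t_2,q_2,\theta_2)$ with four distinct primes.\\

{\bf Step 4: every congruence is safe.} Let $\mathcal F$ be the set of RACSDC forms over $E_2$ of weight $0$ which are Steinberg above $S$, have type $\theta_i$ at $\mathfrak q_i$, and are unramified outside these places and their conjugates. Suppose that $\pi,\pi'\in\mathcal F$ are congruent modulo a place above any prime $p$, and that $\pi'$ is good. We show that $\pi$ is good. Write $\bar r$ for the common reduction over $KE_2$.

Suppose first that $p\in S$. Both forms are ordinary, being Steinberg of weight $0$ above $p$. Let $\Gamma=\bar r(G_{KE_2(\zeta_p)})$. A normal subgroup of $\Gamma$ of index at most $d_0$ cuts out a subfield of $M$, since inertia at $q_i$ has prime order $t_i>d_0$. So it contains the decomposition group at $q_1$, which up to scalars is $\Z/t_1\rtimes\Z/N$.

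We may enlarge $\Gamma$ by scalars and apply \cite[Theorem 2.2]{KLS}. As $N$ is odd, it shows that $\Gamma$ has a normal subgroup $\SL_N(p^a)$ or ${\rm SU}_N(p^a)$. Here $p^a$ is big because $t_1$ is. Hence $\Gamma$ is adequate \cite[Theorem 11.5]{GHT}, and (A4) applies.

Now let $p\notin S$. Choose $i$ with $p\ne t_i,q_i$. The type at $\mathfrak q_i$ makes $\bar r$ irreducible. If it became reducible over $KE_2(\zeta_p)$, it would be invariant under twisting by a power $\bar\varepsilon^{\,c}$ of the cyclotomic character, with $c=j(p-1)/N$ and $0<j<N$.

Look at a place above $p$ where $\pi$ is unramified. By Fontaine--Laffaille theory, the ratio of two inertial characters there has an exponent with digits in $(-N,N)$. The character $\bar\varepsilon^{\,c}$ has all digits equal to $c$, and $N<c<p-N$. This is a contradiction, so $\bar r$ is large.

After a solvable base change, $r(\pi)$ and $r(\pi')$ connect at all places prime to $p$, because the Steinberg component is irreducible. They also connect at the Fontaine--Laffaille places. There remains $\mathfrak q_i$, when $p=q_i$. There both local representations admit lattices with the same semisimple reduction, which is tame.

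By ($*$), after conjugating the coefficients of $\pi'$ by an element of inertia at $p$, these lattices lie on the same geometric component. This conjugation changes neither goodness, nor the reduction, nor the local types. The choice of lattice is irrelevant after a finite base change \cite[\S1.4]{BLGGT}. So (A3) applies.\\

{\bf Step 5: there are enough congruences.} Let $G'$ be the totally definite unitary group over $E_2^+$, quasi-split at all non-split finite places, attached to a division algebra ramified exactly above $S$ and at the $\mathfrak q_i$ and their conjugates. It exists because $N$ is odd. Let $U$ be a maximal compact subgroup of $G'(\A_f)$, hyperspecial away from these places, and view $\theta=\theta_1\theta_2$ as a character of $U$.

Let $\mathcal A$ be the space of functions on $G'(E_2^+)\backslash G'(\A_f)$ which transform under $U$ by $\theta$. By base change and descent (see \cite[\S3.3]{CHT}), its Hecke eigensystems are those of $\mathcal F$. The $t_i$ are prime to the orders of the stabilizers. So $\mathcal A$ has an orthogonal basis $(b_x)$ indexed by the double cosets, and Hecke operators have integral matrices in it.

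Let $e$ be the projector onto the good eigenspaces. By Step 4, at every finite place of $\overline\Q$ it is a sum of idempotents of the completed Hecke algebra. So its matrix entries are algebraic integers.

Every Galois conjugate of $e$ is a sum of Hecke projectors in the conjugate space, hence an orthogonal projector. Thus all conjugates of a diagonal entry lie in $[0,1]$, and that entry is $0$ or $1$. It follows that $e$ is multiplication by the indicator function of a set $Y$ of double cosets.

By strong approximation, the double cosets are connected by the standard Hecke correspondences at finitely many split places. These places need only generate a class group of $U(1)$ which does not involve the $q_i$. So we may fix them beforehand, and take the $t_i$ larger than the degrees of these correspondences.

A matrix entry between neighbouring double cosets is then a nonempty sum of fewer than $\min(t_1,t_2)$ roots of unity of order dividing $t_1t_2$. Such a sum is nonzero \cite{LL}. Since $e$ commutes with the Hecke operators, $Y$ is empty or everything. It is not empty, thanks to $\Pi^0$. So every form in $\mathcal F$ is good. \qed

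\section{In which a converse theorem is stated, and its hypothesis becomes an identity between two series}

{\bf Definition}: A datum $\sigma$ is \emph{nice} if the products over the finite places $L_f(s,\sigma)$ and $L_f(s,\sigma^\vee)$ are entire, have polynomial growth in vertical strips, and satisfy
$$L_f(s,\sigma)=\varepsilon_f(s,\sigma)\,\gamma_\infty(s,\sigma)\,L_f(1-s,\sigma^\vee).$$

Niceness is invariant under induction. By Rankin--Selberg theory \cite{JPSS}, $\pi\otimes\pi'$ is nice if $\pi,\pi'$ are isobaric sums of unitary cusp forms, and no constituent of $\pi$ has the same rank as one of $\pi'$. At a complex place, the $\gamma$-factor of a tensor product depends only on the two infinitesimal characters.\\

{\bf Definition}: Let $E$ be admissible, $N$ an odd prime, and $u$ a prime split completely in $E$. Then $\cT(N,u,C)$ is the set of twists, by finite order characters of $F$, of the RACSDC representations of $\GL_N(\A_E)$ with two properties. They are supercuspidal at all places above $u$. Their archimedean parameters $\bigoplus(z/\bar z)^{\lambda_i}$ satisfy
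\begin{equation}\label{spread}
\Big|\sum\epsilon_i\lambda_i\Big|>C\qquad\text{for all nonzero }\epsilon\in\{0,\pm1\}^N.
\end{equation}

\begin{teo}\label{conv}
Let $\sigma$ be a datum of rank $n$ over an admissible $E$, and let $N\ge\max(5,2n+1)$ be prime. Take two primes $u>N$, split completely in $E$ and unramified for $\sigma$. Suppose that for each of them there is a $C$ such that $\sigma\otimes\Pi$ is nice for all $\Pi\in\cT(N,u,C)$. Then $\sigma$ is automorphic.
\end{teo}

The proof ends in Section 5. We may assume that $N=2n+1$. Otherwise, add $j$ copies of the trivial character, or of a nontrivial character $\chi$ of finite order unramified at both primes $u$. We obtain isobaric representations $x_1,x_2$ with $x_1\boxplus\chi^{\boxplus j}=x_2\boxplus1^{\boxplus j}$, so $1^{\boxplus j}$ can be removed from $x_1$.

By strong multiplicity one \cite{JS}, it suffices to fix one $u$ and match $\sigma$ at the places not above it. Finally, we twist $\sigma$ by a primitive Dirichlet character of conductor $u^2$.\\

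{\bf The two series.} We realize $\sigma$ as a representation of $\GL_n(\A_E)$ with a Whittaker functional $\Wh$. At a finite place we take the standard module. At an infinite place we take the irreducible generic principal series with the given infinitesimal character.

Let $U_0$ be the upper unipotent subgroup and $R$ the mirabolic subgroup. For a nonzero row vector $v\in E^n$, choose $\gamma_v\in\GL_n(E)$ with last row $v$, and put
$$\ell_v(w)=\sum_{\gamma\in U_0(E)\backslash R(E)}\Wh(\sigma(\gamma\gamma_v)w),\qquad \ell_0=0.$$
Then $\ell_v\circ\sigma(\gamma)=\ell_{v\gamma}$ for $\gamma\in\GL_n(E)$. We use the usual gauge estimates \cite{CPS}. For $w_f$ in a fixed finite dimensional space, the series for $\ell_v(\sigma(g)w)$ converges absolutely. It is bounded by a fixed power of $\|g\|$ and of the height of $v$, times a fixed seminorm of $w_\infty$. Our aim is to show that $\ell_v$ hardly depends on $v$.

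Let $V=\Lambda_0\oplus Ee\oplus\Lambda_1$ be a Hermitian space, where $\Lambda_0,\Lambda_1$ are isotropic of dimension $n$ and orthogonal to $e$. Let $G=U(V)$, and let $H$ be the stabilizer of $e$. Let $M=\GL(\Lambda_0)\subset H$ be the Levi subgroup, and $U$ the unipotent radical of the stabilizer of $\Lambda_0$ in $G$. Put $U_H=U\cap H$, $P=MU_H$ and $Q=MU$. Bars denote the opposite groups. For $x\in\Lambda_0=E^n$, let $n(x)\in U/U_H$ satisfy $n(x)^{-1}e=e+x$.

A \emph{section} is a smooth map $\varphi:G(\A)\to\sigma$ with
$$\varphi(pg)=\delta_P^{1/2}(p)\,|\det p|^{s-1/2}\sigma(p)\varphi(g)\qquad(p\in P(\A)),$$
whose support has compact image under $g\mapsto g^{-1}e$. It is thus a family of vectors in an induced representation of $H$, indexed by the sphere $H\backslash G$. With $\psi$ the standard character of $\A_E/E$, put
$$\lambda_\varphi(g)=\sum_v\ell_v\Big(\int_{\A_E^n}\varphi(n(x)g)\psi(-vx)\,dx\Big),\qquad
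E_\varphi(g)=\sum_{\gamma\in Q(F)\backslash G(F)}\lambda_\varphi(\gamma g).$$

Applying the normalized intertwining operators of \cite{CW} to each member of the family gives $\varphi'$. We view $\varphi'$ as equivariant under $\bar P$. Locally, in the sense of meromorphic continuation,
\begin{equation}\label{inv}
\varphi_v(g)=C_v(s)\int_{U_H}\varphi'_v(ug)\,du,
\end{equation}
where $C_v$ is an Asai $\gamma$-factor times an exponential. Up to a Weyl element, $\varphi'$ is a section at $1-s$ for the conjugate dual of $\sigma$. So it has its own series $E_{\varphi'}$, a sum over $\bar Q(F)\backslash G(F)$.

Two features will matter. First, $\varphi\mapsto\varphi'$ commutes with multiplication by functions of $g^{-1}e$. Secondly, the term $\gamma$ of $E_{\varphi'}(1)$ involves $\varphi'$ only at points $g$ with $g^{-1}\Lambda_1=\gamma^{-1}\Lambda_1$. At those points $g^{-1}e$ is orthogonal to this rational subspace.\\

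{\bf The sections away from $u\infty$.} Let $S$ consist of the places above $2u\infty$ and those where $\sigma$, $E/F$ or $\psi$ ramify. Write $K_v$ for the standard maximal compact subgroup of $G(F_v)$.

Outside $S$, let $\varphi_v$ be $L(2s,\sigma_v,{\rm As})$ times the normalized spherical section supported on $H(F_v)K_v$. Then $\varphi_v'$ is the analogous section at $1-s$.

At $v\in S$ prime to $u\infty$, fix $w_v$ with $\Wh(w_v)\ne0$ and a small congruence subgroup $K'_v$. Let $\varphi_v$ be supported on $P(F_v)K_v'$ and equal to $P_v(s)w_v$ on $K'_v$. Here $P_v$ is a nonzero polynomial in $q_v^{-s}$, specified below.

We also allow right translates by $G(\A_f^u)$, and multiplication by the indicator function of an open compact subset of the sphere over $\A_f^u$. We write $\mathcal N$ for the level of this cutoff.

Write $h(g)=|\det m|^{-1}$, where $m$ is the $M$-component of $g$ in the Iwasawa decomposition. Up to constants, $h(g)$ is the height of $g^{-1}\Lambda_0$. For an untranslated section we have
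\begin{equation}\label{bound}
|\lambda_\varphi(\gamma g)|\ll h(\gamma g)^{-\re s}\big((1+h(\gamma g))\,\|g\|\,\mathcal N\big)^A\,|\varphi_\infty|,
\end{equation}
and at most $O((T\|g\|)^A)$ nonzero terms have $h(\gamma g)\le T$. Here $|\cdot|$ is a fixed seminorm, and \emph{$A$ does not depend on $s$}.

To see this, use reduction theory to choose $\gamma$ modulo $M(F)$ so that $\|m\|$ is polynomial in $(1+h)\|g\|$. The compact support on the sphere bounds the $U(1)$-component. The $x$-integral is then a Schwartz function of $vm$, supported on a lattice with denominators polynomial in $\mathcal N$. Its finite part takes values in a fixed finite dimensional space. So the gauge estimate gives (\ref{bound}). The same holds for $\varphi'$, with $1-s$ in place of $s$.

\begin{prop}\label{orth}
Let $b$ be large, and such that no operator (\ref{inv}) has a pole on $\re s=b$. Suppose that $\varphi'_\infty$ and $\varphi'_u$ are entire in $s$, with polynomial growth in vertical strips. Let $c(s)$ be entire and rapidly decreasing in vertical strips. Put
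$$\Delta=\int_{\re s=b}c(s)E_\varphi\,ds-\int_{\re s=-b}c(s)E_{\varphi'}\,ds.$$
Let $\tau$ be a cuspidal representation of $G$ which is supercuspidal above $u$. Suppose that $\tau_\infty$ is a discrete series whose parameter satisfies (\ref{spread}), with $C$ large in terms of $b$ and $\sigma$. Then $\Delta$ is orthogonal to $\tau$.
\end{prop}

Proof: At infinity, (\ref{inv}) has polynomial growth on the line and loses finitely many derivatives, by the functional equation in \cite[Theorem 10.1.5]{Wal}. So $\Delta$ is well defined. Unfolding gives
$$\int_{[G]}E_\varphi\cdot\tau=\int_{U_0U_H\backslash G(\A)}\Wh(\varphi(g))\,W_\tau(g)\,dg=:Z(\varphi),$$
and similarly for $\varphi'$. So we may assume that $\tau$ is generic.

By \cite{Mok}, $\tau$ has a base change $\Pi$ which is compatible at all places. It is cuspidal because of $u$, and it lies in $\cT(N,u,C)$. Hence $\Pi_v$ and $\tau_v$ are tempered for all finite $v$.

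The integral $Z(\varphi)$ is an average, over a compact part of $H\backslash G$, of the Eulerian integrals of \cite{BAS}. Its factor $Z_v$ equals $L(s,\Pi_v\times\sigma_v)$ when everything is unramified. At every finite place, \cite[Theorems 1.1 and 1.2]{CW} give
\begin{equation}\label{lfe}
Z_v(\varphi_v')=\omega_{\tau_v}(-1)^n\,\gamma(s,\Pi_v\times\sigma_v)\,Z_v(\varphi_v)
\end{equation}
for irreducible $\sigma_v$. We have absorbed into the operator the elementary factors that do not depend on $\tau$.

\emph{Finite places prime to $u$.} Write $\sigma_v$ as induced from tempered representations twisted by $|\det|^{a_i}$, and let $a=(a_i)$ vary. For $v\in S$, take $P_v$ to be the specialization of a polynomial in $q_v^{-s},q_v^{-a_i}$ which clears the poles of $\varphi'_v$. It does not depend on $\tau$.

The quotient $Z_v(\varphi_v)/L(s,\Pi_v\times\sigma_v)$ is holomorphic when $\re s$ is large compared with $|\re a|$. Now let $\re a$ be small. By temperedness the integral converges for $\re s>1/4$, and its dual converges for $\re s<3/4$. By (\ref{lfe}), the quotient is then holomorphic for all $s$.

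Bochner's tube theorem makes it entire in $(s,a)$. Hence (\ref{lfe}) holds for our $\sigma_v$, and $Z_v(\varphi_v')$ is an entire periodic multiple of $L(1-s,\Pi_v^\vee\times\sigma_v^\vee)$.

\emph{Places above $u$.} Here $W_\tau$ has compact support modulo the centre and $U_0U$, so $Z_u(\varphi'_u)$ is entire. The identity (\ref{lfe}) again extends by continuation in $a$.

\emph{Infinite places.} The exponents of a discrete series are restrictions of Weyl translates of its parameter, and they are positive. By (\ref{spread}) they are $\gg C$. They control the decay of Whittaker functions \cite[\S15.2]{Wal}. So for large $C$, $Z_\infty(\varphi)$ converges absolutely for $\re s\ge-b$, and $Z_\infty(\varphi')$ for $\re s\le b$.

We claim that (\ref{lfe}) holds in this strip for the product of the infinite places. This case is not covered by \cite{CW}. Suppose first that $\sigma_\infty$ is the component of a sum $\sigma^0$ of unitary Hecke characters. The integral over $[H]$ of $\tau$ against the Eisenstein series induced from $\sigma^0$ unfolds to the same Euler product. Compare its functional equation with that of $L(s,\Pi\times\sigma^0)$, and with (\ref{lfe}) at the finite places. This gives the claim.

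Such $\sigma_\infty$ are dense among the unitary principal series, and both sides are meromorphic in the inducing parameters. So the claim holds in general.

We can now use the niceness of $\sigma\otimes\Pi$. It shows that $Z(\varphi')$ is holomorphic for $|\re s|\le b$, with polynomial growth. Together with (\ref{lfe}) it shows that $Z(\varphi')=Z(\varphi)$ on $\re s=b$, since the signs multiply to $1$. Shifting the contour finishes the proof. \qed

\section{In which the identity is made to yield approximate automorphy}

Let $k\to+\infty$ through $u^{-2}(1+u\Z)$. Let $v_*=(0,\dots,0,1)$, and let $\mathcal V$ be a small convex neighbourhood of $v_*$ in $E_\infty^n$. Let $\bar B\subset M$ be the lower Borel subgroup, and put $\bar B_H=\bar B\bar U_H$. Above $u\infty$ we write $\sigma$ as induced from $\bar B$. Then $\varphi'$ becomes a scalar function there, equivariant under a character $\chi_s$ of $\bar B_H$.\\

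{\bf The frequency.} Let $\nu$ be a nonzero scalar fixed by conjugation, let $J$ be a nonzero multiple of the lower shift matrix, and put $A=\nu+J$. For $v$ near $v_*$, consider the skew-adjoint endomorphisms
$$\xi=\begin{pmatrix}A&y&0\\ v&z&-y^*\\0&-v^*&-A^*\end{pmatrix}.$$
The quotient of $\det(T-\xi)$ by $\det(T-A)\det(T+A^*)$ is
$$T-z-v(T-A)^{-1}y-y^*(T+A^*)^{-1}v^*.$$
The vector $v$ is cyclic for $A$, and $\nu\ne-\nu$. So, by partial fractions, we can choose $y$ and $z$, continuously in $v$, to give $\xi$ any prescribed characteristic polynomial with the skew-adjoint symmetry.

At infinity we prescribe roots $i\lambda_j^0$, where the $\lambda_j^0$ are real and no nontrivial signed sum of them vanishes. We view $\xi=\xi(v)$ as a real linear form on the Lie algebra. With suitable normalizations it has these properties:
\begin{itemize}
\item it is $d\log|\det|$ on $\bar B_H$, and zero on $U_H$;
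\item $e^{i\xi}$ is the Whittaker character on $U_0$, and $\psi(vx)$ on $n(x)$.
\end{itemize}

Use the local slice $\mathbf y\mapsto n_0\,u\,n(x)\exp(y')$ to $\bar B_H\backslash G$. Here $n_0\in U_0$ and $u\in U_H$ are taken in exponential coordinates, and $y'$ runs over the remaining directions. These directions move $e$ off the plane $e+\Lambda_0$. Let $\beta\ge0$ be a product of fixed bump functions in the four coordinates. On the slice put
$$\varphi'_\infty(\mathbf y)=\beta(\sqrt k\,\mathbf y)\,e^{ik\xi(\mathbf y)},$$
and extend by $\chi_s$. We take $c(s)=Y^se^{(s-ik)^2}$, with $Y$ to be chosen.

Above $u$ we take $v=v_*$, and a characteristic polynomial which is irreducible mod $u$. The scalar $\nu$ is dictated by the character of conductor $u^2$. Then $\xi$ defines a character $\chi_\xi(1+X)=\psi(u^{-2}\xi(X))$ of the first congruence subgroup $K(u)$, which agrees with $\chi_s$ on $\bar B_H\cap K(u)$. We let $\varphi'_u$ be supported on $\bar B_HK(u)$, and equal to $\chi_\xi$ on $K(u)$.

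No proper subspace mod $u$ is stable under $\xi$, so $\chi_\xi$ is nontrivial on every unipotent radical. Hence $\Delta$ is cuspidal, and only representations which are supercuspidal above $u$ occur in it.

By (\ref{inv}), the restriction of $\varphi$ to the plane is
\begin{equation}\label{plane}
\varphi(n(x))=\rho(s)\;\beta(\sqrt kx_\infty)\psi(kvx_\infty)\;1_{u\cO}(x_u)\psi(kv_*x_u)\;1_{\cL_0}(x^u_f)\;w.
\end{equation}
Here $\cL_0$ is a fixed lattice. The vector $w=w^{(k)}$ is independent of $s$ and $v$, and its finite part is fixed. Above $u\infty$ it is a bump function on $U_0$ times $n_0\mapsto\psi(a_kn_0a_k^{-1})$, where $a_k={\rm diag}(k^{n-1},\dots,1)$. The scalar $\rho(s)$ is a power of $k$ times the product of $L^S(2s,\sigma,{\rm As})$, the $P_v$, the $C_v$ above $u\infty$, and a constant.

We choose $b$ so that $\rho$ has no zero or pole near $\re s=b$. Put $\kappa=\int c(s)\rho(s)\,ds$. As a function of $\log Y$, $Y^{-b}\kappa$ is a Fourier transform. Its $L^2$-norm is at least $k^{-O_b(1)}$, and a small contour shift bounds it by $k^{O_b(1)}\min(Y,1/Y)^{\epsilon}$. So we can fix $Y$ with
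$$Y^{\pm1}\le k^{O_b(1)},\qquad|\kappa|\ge k^{-O_b(1)}.$$

Let $\Omega=\Omega_\infty\times(M\cap K(u))$, where $\Omega_\infty$ is a small neighbourhood of $1$ in $\GL_n(E_\infty)$.

\begin{prop}\label{key}
Let $g\in\Omega\times\GL_n(\A_{E,f}^u)$ and $v_0,t\in E^n$. Suppose that $v_0\in k\mathcal V$ and $|t|\le1$ at infinity, and that $v_0-kv_*$ and $t$ lie in $u^{-1}\cO^n$ above $u$. Let $\hh$ bound $k$, $\|g\|$ and the heights of $v_0,t$. There is a constant $A$ such that, for every $L$,
$$\big|(\ell_{v_0+t}-\ell_{v_0})(\sigma(g)w)\big|\ll_L k^{-L}\hh^A.$$
\end{prop}

Proof: Take $v=v_0g_\infty/k$ in the definition of $\varphi'_\infty$. Let $x_1+\cL$ be a coset of a lattice in $(\A_{E,f}^u)^n$ on which $\psi(tx)$ is trivial. Put
$$\phi(x)=\beta(\sqrt k\,g_\infty^{-1}x_\infty)\psi(v_0x_\infty)\;1_{u\cO}(x_u)\psi(v_0x_u)\;1_{x_1+\cL}(x_f^u),$$
$$D(\phi)=\sum_{v'}(\ell_{v'+t}-\ell_{v'})(\sigma(g)w)\,\hat\phi(v').$$

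It suffices to prove $D(\phi)\ll_Lk^{-L}\hh^A$, where $\hh$ now also bounds the heights of $x_1$ and $\cL$. Indeed, a combination of such cosets gives the function $\psi(v_0x)$ on $m^{-1}\hat\cO^n$, for an integer $m$ prime to $u$. Its Fourier transform restricts $v'-v_0$ to $m$ times a fixed lattice. The archimedean transform decays rapidly beyond $|v'-v_0|=\sqrt k$, while $\ell_{v'}$ grows polynomially. So $m$ of size $k^L\hh^{O(1)}$ isolates the term $v'=v_0$.

In what follows, \emph{exponents written $O(1)$ do not depend on $b$ or $L$}. We take an integer $X$, prime to $u$, of size $k^L\hh^{O_b(1)}$. We make it so large that every loss $\hh^{O_b(1)}$ below is at most $X$.

Let $a\in\GL_n(\A_{E,f}^u)$ be the scalar $X^{-1}$. Then $|\det a|=X^{f}$, with $f=n[E:\Q]$. We take $X$ divisible enough that $ag\cL_0$ contains $x_1+\cL$.

Translate $\varphi$ by $ag$. Divide it by a scalar, of size $X^{f\re s+O(1)}$, and cut it off by the condition that the $\Lambda_0$-coordinate of the point of the sphere lies in $x_1+\cL$. By (\ref{plane}), its restriction to the plane becomes $\rho(s)\phi(x)\sigma(g)w$. We will impose further cutoffs of level $X^{O(1)}$, and evaluate $\Delta$ at $1$.\\

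{\bf (1) Only one term of the first series matters.} In $\bigwedge^nV$, the line $\bigwedge^n\Lambda_0$ is the only one of highest weight for the centre of $M$. So if $\gamma^{-1}\Lambda_0\ne\Lambda_0$, then $h(\gamma ag)\ge X^{1-f}\hh^{-O(1)}$. By (\ref{bound}), these terms contribute $X^{O(1)-b}$ in total.

The terms with $\gamma^{-1}\Lambda_0=\Lambda_0$ are indexed by $\zeta\in U(1)(F)$. On the support, $\zeta$ is bounded at the finite places and within $O(k^{-1/2})$ of $1$ at infinity. So only $\zeta=1$ remains.\\

{\bf (2) The second series sees one rational point at a time.} By (\ref{bound}), the terms whose height $h$ exceeds $X^{f+1}$ contribute $X^{O(1)-b}$. The others belong to rational subspaces $\Lambda'=\gamma^{-1}\Lambda_1$ of height $X^{O(1)}$. We call $\Lambda'$ \emph{active} if one of these terms meets the support of $\varphi'$.

An active $\Lambda'$ is close to $\Lambda_1$ above $u\infty$, so it pairs perfectly with $\Lambda_0$. There is then a unique $p=p(\Lambda')\in\Lambda_0$ with
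$$e+p\perp\Lambda'.$$
This point is rational, has height $X^{O(1)}$, and vanishes mod $u$. By linear algebra, at any finite place $z$:
\begin{itemize}
\item[($**$)] if a vector orthogonal to $\Lambda'$ is within $\epsilon$ of $e+x$, with $x\in\Lambda_0$ of size $X^{O(1)}$, then $|p-x|_z\le\epsilon X^{O(1)}$.
\end{itemize}

Fix a finite place $z_0\nmid u$. Split $x_1+\cL$ into $X^{O(1)}$ cosets of $z_0$-radius $X^{-C_1}$, and treat each one separately. Cut the section off to the $z_0$-ball of that radius about $e+x_1$. For a large constant $C_1$, ($**$) and the product formula show that all active subspaces have the same point $p$.

Suppose that $p\notin x_1+\cL$. Then this fails at some place $z\nmid u$ of norm $X^{O(1)}$. Cut the section off at $z$ to within $X^{-C_2}$ of the plane. For a large constant $C_2$, ($**$) shows that no subspace is active any more.

These cutoffs do not change the restriction to the plane. So in all cases we may assume that
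$$p(\Lambda')\in x_1+\cL\quad\text{for every active }\Lambda'.$$

{\bf (3) The active terms can be removed.} Multiply the archimedean component of $\varphi'$ by
$$\Theta(g')=\psi_f^u(tx_1)\,\psi_\infty\big(t\,p(g'^{-1}\Lambda_1)\big)-1,$$
and redefine $\varphi$ by (\ref{inv}). The function $\Theta$ is left $\bar P$-invariant and smooth on the support. Its derivatives are bounded because $|t|\le1$.

On an active term, $\Theta$ is the constant $\psi(tp)-1$. This is zero because $t$ and $p$ are rational.

On the other hand, at $g'=u\,n(x)$ with $u\in U_H$, the vector $e+x$ is orthogonal to $g'^{-1}\Lambda_1$. So $p(g'^{-1}\Lambda_1)=x$, whatever $u$ is. By (\ref{inv}), the restriction of $\varphi$ to the plane is therefore multiplied by $\psi(tx)-1$. With (1) and (2) we get
\begin{equation}\label{main}
\Delta(1)=\kappa\,D(\phi)+O\big(X^{O(1)-b}\big).
\end{equation}

{\bf (4) $\Delta$ is very small.} Call a section a \emph{packet} if, on the slice, it has the form $\beta_1(\sqrt k\,\mathbf y)e^{ik\xi(\mathbf y)}$. Here $\beta_1$ has fixed compact support, and each of its derivatives is bounded polynomially in $s-ik$, uniformly in $k$. Before translation by $g_\infty$, our section $\Theta\varphi'_\infty$ is a packet.

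An element $\mathsf X$ of the Lie algebra acts by a first order operator with smooth coefficients. At $\mathbf y=0$ it multiplies the exponential by $ik\xi(\mathsf X)+O(1+|s-ik|)$. Since $|\mathbf y|\ll k^{-1/2}$ on the support, $\mathsf X-ik\xi(\mathsf X)$ sends a packet to $\sqrt k$ times a packet.

Let $z_j$ be generators, of degrees $d_j$, of the centre of the enveloping algebra. Let $c_j$ be the values of their symbols at $i\xi$, and put
$$\mathcal D=\sum_j(k^{-d_j}z_j-c_j)^*(k^{-d_j}z_j-c_j).$$
Then $\mathcal D^r$ sends a packet to $k^{-r}$ times a packet. The map from sections to $\Delta$ is equivariant. So (\ref{bound}) and cuspidality give
$$\|\mathcal D^r\Delta\|_2\ll_rk^{-r}X^{O_b(1)}.$$

Fix a small $\epsilon>0$, and consider an irreducible unitary representation on which $\mathcal D\le\epsilon$. Its infinitesimal character is within a small multiple of $k$ of $k\lambda^0$. So its pairing with every root has real part $\gg k$ in absolute value.

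The continuous Langlands parameter of a unitary representation has bounded real part, and every non-compact Cartan subgroup of $U(n+1,n)$ has a real root. Hence the representation is a discrete series, and it satisfies (\ref{spread}) with $C\gg k$. By Proposition \ref{orth}, it does not occur in $\Delta$ when $k$ is large.

So $\mathcal D\ge\epsilon$ on the spectrum of $\Delta$, and $\|\Delta\|_2\ll_rk^{-r}X^{O_b(1)}$. The same holds for the derivatives of $\Delta$, and hence for $\Delta(1)$ by Sobolev's inequality.

Finally, fix $b$ so large that the error in (\ref{main}), divided by $\kappa$ and summed over the cosets in (2), is $O(X^{-1})$. Then take $r$ large in terms of $L$. This gives the required bound for $D(\phi)$. \qed

Put $f_k(g)=\ell_{v_*}(\sigma(g)w^{(k)})$. For $\gamma\in\GL_n(E)\cap\Omega$, join $kv_*$ to $kv_*\gamma$ by $O(k)$ equal steps, their number being prime to $u$. Apply Proposition \ref{key} to each step, and divide by the value of the central character of $\sigma$ at $k$. We get
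\begin{equation}\label{approx}
|f_k(\gamma g)-f_k(g)|\ll_Lk^{-L}(\|\gamma\|\,\|g\|)^A\qquad\big(g\in\Omega\times\GL_n(\A_{E,f}^u)\big).
\end{equation}

\section{In which approximate automorphy is seen to be enough}

Let $M$ now be any product of general linear groups over $E$. Let $K$ be an open normal subgroup of the standard maximal compact subgroup of $M(\A_f)$.\\

{\bf Definition}: A family $\Phi_k$ of smooth functions on $[M]/K$ is \emph{moderate} if there is an $A$ such that $|D\Phi_k(g)|\ll_Dk^{A_D}\|g\|^A$ for every $D$ in the enveloping algebra. It is \emph{negligible} if moreover $|\Phi_k(g)|\ll_Lk^{-L}\|g\|^{A'}$ for some $A'$ and all $L$.\\

By interpolation, the derivatives of a negligible family are negligible. Let $\mathcal Z$ be the algebra generated by the centre of the enveloping algebra and the Bernstein centres of level $K$ at finitely many places.

\begin{lema}\label{quasi}
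Let $\mathfrak m$ be a maximal ideal of $\mathcal Z$. Suppose that $\Phi_k$ is moderate and not negligible, while $T\Phi_k$ is negligible for every $T\in\mathfrak m$. Then $\mathfrak m$ is the character of a representation induced from a cuspidal representation of level $K$ of a Levi subgroup.
\end{lema}

Proof: We use induction on the semisimple rank. Suppose first that the constant term along a proper parabolic subgroup is not negligible. Translate it by suitable elements of the maximal compact subgroup and restrict it to the Levi subgroup. We get a moderate family there which is not negligible.

The analogue of $\mathcal Z$ for the Levi subgroup is finite over $\mathcal Z$. So, modulo negligible families, this family generates a nonzero finite dimensional module. We apply the induction hypothesis to an eigenvector in it.

Suppose now that all proper constant terms are negligible. Modulo negligible families, the central real torus $A_M$ acts by a character. After a twist we may therefore work on $A_M\backslash[M]$. On a Siegel set, a function of uniform moderate growth is approximated by its constant terms \cite[I.2.10]{MW}. This gives
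$$|\Phi_k(g)|\le k^{A_1}\|g\|^{-1}+\text{negligible},$$
and the same for derivatives.

Assume that the conclusion fails. By Langlands' spectral decomposition, the spectrum of $\mathcal Z$ on $L^2(A_M\backslash[M])^K$ is a closed set which misses $\mathfrak m$. So $\|\Psi\|_2\ll\sum\|T_i\Psi\|_2$ for compactly supported $\Psi$, where the $T_i$ generate $\mathfrak m$.

Take for $\Psi$ a smooth truncation of $\Phi_k$ at $\|g\|\asymp k^B$. The right side is $O(k^{A_2-B})$, with $A_2$ independent of $B$. As $B$ is arbitrary, interpolation shows that $\Phi_k$ is negligible. This is a contradiction. \qed

End of the proof of Theorem \ref{conv}: Let $K$ fix $w_f$, and be maximal at the unramified places of $\sigma$ prime to $u$. Take neighbourhoods $\Omega''\subset\Omega'$ of $1$, with $\Omega'\Omega'^{-1}\subset\Omega$.

By weak approximation, $\GL_n(E)$ has a measurable fundamental domain inside $\Omega''\times\GL_n(\A_{E,f}^u)$. We can choose it so that the norm of each point is polynomial in the least norm in its orbit. Convolve its indicator function with a fixed bump function, to get a right $K$-invariant partition of unity $\chi$. Put
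$$\Phi_k(g)=\sum_{\gamma\in\GL_n(E)}\chi(\gamma g)f_k(\gamma g).$$

This family is moderate. By (\ref{approx}), it differs negligibly from $f_k$ on $\Omega'\times\GL_n(\A_{E,f}^u)$. The centre of the enveloping algebra, and the Bernstein centres away from $u$, act on $f_k$ by their characters on $\sigma$. So they act on $\Phi_k$ by the same characters, up to negligible families.

The family is not negligible. To see this, let $g_k$ be the component of $a_k^{-1}$ in $\GL_n(\A_{E,f}^u)$. Integrate $\Phi_k(n_0g_k)$ over $[U_0]$ against the inverse of $\psi(a_kn_0a_k^{-1})$. By strong approximation we may use a fundamental domain whose component above $u\infty$ lies in $\Omega'$. So, up to a negligible error, the result is $\Wh(\sigma(a_kg_k)w)$.

Above $u\infty$, the Jacquet integral cancels the oscillation of $w$ and leaves the integral of a bump function. Elsewhere we get a fixed nonzero number. Hence $|\Wh(\sigma(a_kg_k)w)|\ge k^{-O(1)}$.

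Lemma \ref{quasi} now applies for every finite set of places prime to $u$. There are only finitely many cuspidal data of level $K$ with the given infinitesimal character, so one of them serves for all these sets. Its isobaric sum matches $\sigma$ away from $u$, and is unramified there wherever $\sigma$ is. \qed

\section{In which the converse theorem is applied to inductions, and then twice to tensor products}

We may assume that the given cuspidal representations are unitary. We start with two lemmas.

\begin{lema}\label{down}
Let $\sigma$ be a datum over $F$. If $\sigma_E$ is automorphic for all admissible $E$ with $d$ large, then $\sigma$ is automorphic.
\end{lema}

Proof: Let $\eta_d$ be the character of $E/F$. Quadratic induction \cite{AC} gives an isobaric $x_d\approx\sigma\oplus\sigma\eta_d$. Let $y_d$ be the sum of its constituents on whose parameters inertia above $d$ acts trivially. For $d'\ne d$, strong multiplicity one gives
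$$x_d\boxplus x_d\eta_{d'}=x_{d'}\boxplus x_{d'}\eta_d.$$

Keeping the constituents with trivial inertia above $d'$, we find $x_d=y_{d'}\boxplus y_{d'}\eta_d$. Doing the same above $d$, we find $y_d=y_{d'}$. Call this $y$. For any finite place $v$ we can choose $d$ so that $v$ splits in $E$. Hence $y\approx\sigma$, and $y$ is unramified wherever $\sigma$ is. \qed

\begin{lema}\label{strong}
Let $\sigma$ be obtained from a unitary cuspidal $\pi$ by restriction, by induction, or by tensoring with a datum which is tempered at all finite places. Suppose that $\sigma\approx x$, with $x$ isobaric. Then the constituents of $x$ are unitary, and $x_v=\sigma_v$ at all finite places.

If moreover $\sigma_v$ is tempered at a real place $v$, with nonzero integral weights, then $x_v=\sigma_v$ there too.
\end{lema}

Proof: The series $\log L^S(s,\sigma\otimes\bar\sigma)$ is dominated by a multiple of $\log L^S(s,\pi\times\bar\pi)$. So it converges for $\re s>1$. A constituent of $x$ with largest central exponent $a>0$ would give it a singularity at $1+2a$. The same applies to the dual, so all constituents are unitary.

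Now $x_v$ and $\sigma_v$ both have exponents in $(-1/2,1/2)$ \cite{JS}. Both are therefore the unique generic parameter with their semisimplification.

At the real place, the bound on exponents excludes one-dimensional summands. It also forces each two-dimensional summand to have weights $\pm\lambda$. \qed

Proof of Theorem \ref{induc}: Let $\pi$ be cuspidal of rank $m$ over $K$, and put $\sigma=(\Ind_K^F\pi)_E$. Take $N$ large, and $u$ split completely in $KE$. Let $\Pi\in\cT(N,u,C)$. By Proposition \ref{bc}, the datum $\Pi_{KE}$ is cuspidal of rank $N>m$. So
$$\sigma\otimes\Pi=\Ind_{KE}^E(\pi_{KE}\otimes\Pi_{KE})$$
is nice. Theorem \ref{conv} and Lemma \ref{down} show that $\Ind_K^F\pi$ is automorphic. Composing with quadratic induction, we can also induce from any CM extension of $F$.

Now let $\pi$ be cuspidal of rank $m$ over $F$, and let $E$ be admissible over $K$. For $\Pi\in\cT(N,u,C)$, the datum $x=\Ind_E^F\Pi$ is that of a unitary isobaric representation, by the above and Lemma \ref{strong}. Above $u$ it is a sum of irreducible parameters of dimension $N$. So its constituents have rank at least $N>m$, and $\pi\otimes x=\Ind_E^F(\pi_E\otimes\Pi)$ is nice. Hence $\pi_K$ is automorphic.

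Finally, let $\rho$ be an irreducible Artin representation as in the statement. By Brauer's theorem it is an integral combination of inductions of characters from totally real or CM fields. So $\rho\approx\sum n_i\pi_i$, with $n_i\in\Z$ and the $\pi_i$ distinct, unitary and cuspidal. The order of the pole of $L^S(s,\rho\otimes\rho^\vee)$ at $s=1$ is $1$, and it also equals $\sum n_i^2$. As the rank is positive, $\rho$ is cuspidal. \qed

The same argument turns potential automorphy into automorphy.

\begin{lema}\label{regular}
Let $\Pi_i\in\cT(N_i,u_i,C_i)$ for $i=1,2$, with $C_2$ large in terms of $\Pi_1$. Then $\Ind_E^F(\Pi_1\otimes\Pi_2)$ is the datum of an isobaric sum of unitary cusp forms.
\end{lema}

Proof: We may remove the twists by characters of $F$. By (\ref{spread}), the compatible system attached to $\Pi_1\otimes\Pi_2$ is regular. It is also pure and totally odd polarizable.

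By Patrikis and Taylor \cite[Theorems 2.1 and 1.7]{PT}, it is a sum of systems $r$ with the following property. Over a CM field $E'$, Galois over $F$, each $r$ comes from a RACSDC representation and has an irreducible member. By (A5), $r$ is cuspidal over every intermediate field $E_j\supset E$ with $E'/E_j$ solvable.

Write $1=\sum n_j\Ind_{E_j}^E\chi_j$ by Brauer's theorem. Then
$$\Ind_E^Fr=\sum n_j\Ind_{E_j}^F(r\otimes\chi_j).$$
By Theorem \ref{induc} and local-global compatibility, $\Ind_E^Fr\approx\sum m_i\pi_i$, with the $\pi_i$ distinct, unitary and cuspidal.

Apply the same formula to $r\otimes r^\vee$ and to $r\otimes r^{c\vee}$, and use Rankin--Selberg theory over the $E_j$. It shows that their $L$-functions have poles at $s=1$ of orders $\dim{\rm Hom}(r,r)=1$ and $\dim{\rm Hom}(r,r^c)$. The latter is $0$, because by (\ref{spread}) no two weights of $\Pi_1\otimes\Pi_2$ add up to zero.

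So $\sum m_i^2=1$, and $\Ind_E^Fr$ is cuspidal. Summing over $r$, we conclude with the local argument of Lemma \ref{strong}. \qed

Proof of Theorem \ref{tensor}: Fix an admissible $E$.

We first show that $\pi_E\otimes\Pi_1$ is automorphic for every $\Pi_1\in\cT(N_1,u_1,C_1)$. Take $N_2$ large, $u_2$ unramified for $\pi$ and $\Pi_1$, and $C_2$ large. For $\Pi_2\in\cT(N_2,u_2,C_2)$, Lemma \ref{regular} applies to $x=\Ind_E^F(\Pi_1\otimes\Pi_2)$. Looking above $u_2$, we see that the constituents of $x$ have rank at least $N_2>m$. Hence
$$\pi\otimes x=\Ind_E^F(\pi_E\otimes\Pi_1\otimes\Pi_2)$$
is nice, and Theorem \ref{conv} gives an isobaric $y\approx\pi_E\otimes\Pi_1$. By Lemma \ref{strong}, the constituents of $y$ are unitary, and $y$ has the correct parameter at every finite place.

Now take $N_1$ large, and $u_1$ unramified for $\pi$ and $\pi'$. The constituents of $y$ have rank at least $N_1>m'$, so $y\otimes\pi'_E$ is nice. All infinite places of $E$ are complex, so this datum has the same local factors $L_f$, $\varepsilon_f$ and $\gamma_\infty$ as $(\pi\otimes\pi')_E\otimes\Pi_1$.

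A second application of Theorem \ref{conv} shows that $(\pi\otimes\pi')_E$ is automorphic. Lemma \ref{down} finishes the proof. \qed

\section{In which the conjectures of Ramanujan and Selberg are deduced}

We follow Langlands' tensor power argument \cite{Lan}, taking care over unitarity. At an unramified place, let $\theta_v(\pi)$ be the maximum of $|\log_{q_v}|\alpha||$ over the Satake parameters $\alpha$.\\

Proof of Theorem \ref{raman}(a): Let $F$ first be totally real. By Theorem \ref{tensor}, every tensor power $\pi^{\otimes j}$ is automorphic, and unramified wherever $\pi$ is. If all its cuspidal constituents are unitary, then $j\theta_v(\pi)<1/2$ by \cite{JS}. Letting $j\to\infty$ gives $\theta_v(\pi)=0$. So it remains to prove unitarity.

Let $m\le4$, and let $e_1,e_2$ be the first two elementary symmetric functions of the Satake parameters. Then $q_v^{\theta_v}\ll1+|e_1|+|e_2|^{1/2}$. Apply Rankin--Selberg theory to $\pi$ and, if $m=4$, to its exterior square \cite{Kim}. We find that, for every $\epsilon>0$, the places with $\theta_v>\epsilon$ have density zero. A constituent of $\pi^{\otimes j}$ with central exponent $a$ satisfies $|a|\le j\theta_v$ at every unramified place. Hence $a=0$.

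In the algebraic case, we may assume that the entries of the infinitesimal character lie all in $\Z$ or all in $\frac12+\Z$. Let $X,Y$ be unitary cuspidal representations with this property, and write $X\otimes Y\approx\boxplus\,\pi_i|\det|^{a_i}$ with the $\pi_i$ unitary. By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, we have $a_i\in\frac12\Z$, and the $\pi_i$ have the property too.

Each $L(s,\pi_i)$ has infinitely many zeros with $\re s\ge1/2$. But
$$L^S(s,X\times Y)=\prod L^S(s+a_i,\pi_i)$$
has no zero with $\re s\ge1$, and its factors have only finitely many poles. So $a_i>-1/2$, and dually $a_i<1/2$. Thus $a_i=0$, and we conclude by induction on $j$.

If $F$ is CM, we may assume after a quadratic base change that $v$ is split over $F^+$. We then replace $\pi$ by its induction to $F^+$. The density statement and the property of the infinitesimal character both survive these operations. \qed

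Part (b) needs a little more, because at infinity we control only infinitesimal characters.\\

Proof of Theorem \ref{raman}(b): Suppose that a unitary cuspidal $\pi$ on $\GL_2(\A_\Q)$ has archimedean exponents $\pm\theta$, with $\theta>0$. We know that $\theta\le7/64$. By the proof of (a), all constituents of tensor products of copies of $\pi$ and $\pi^\vee$ are unitary, and tempered at almost all primes.

Form a bipartite graph on the constituents $X$ of the $(\pi\otimes\pi^\vee)^{\otimes j}$ and the constituents $Y$ of the $\pi\otimes(\pi\otimes\pi^\vee)^{\otimes j}$. Join $X$ to $Y$ with the multiplicity of $Y$ in $\pi\otimes X$. This equals the multiplicity of $X$ in $\pi^\vee\otimes Y$, since both are the order of the pole at $1$ of $L^S(s,\pi\otimes X\otimes Y^\vee)$.

The rank is a positive eigenvector of this graph, with eigenvalue $2$. So, as in the McKay correspondence, the graph is an affine Dynkin diagram, finite or infinite.

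Dihedral, tetrahedral and octahedral forms are tempered at infinity, so $\pi$ is none of these. By \cite{KS2}, the graph therefore starts with a path of ranks $1,2,3,4,5$, and it is $\tilde E_8$ or $A_\infty$. It is infinite, because the infinitesimal characters contain the unbounded numbers $2j\theta$. Hence every $\Sym^j\pi$ is cuspidal automorphic. Let $A^j$ be the twist of $\Sym^{2j}\pi$ which occurs in the graph.

Let $m$ be the least integer with $m\theta\ge1/2$, and put $X=\Sym^{m-1}\pi$. The entries of its infinitesimal character lie in $(-1/2,1/2)$. So $X_\infty$ is a unitary principal series, with extreme exponents $\pm(m-1)\theta$.

As in \cite{LRS}, $L_\infty(s,X\times X^\vee)$ then has a pole at $s_0=2(m-1)\theta$, and $1-1/m\le s_0<1$. For every nontrivial even primitive character $\chi$ of conductor prime to $S$, the completed function $L(s,X\times X^\vee\otimes\chi)$ is entire. Therefore
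\begin{equation}\label{vanish}
\prod_{j=0}^{m-1}L^S(s_0,A^j\otimes\chi)=0.
\end{equation}

Each factor has degree $d\le2m-1$, so $d(1-s_0)<2$. Its coefficients are $O(n^\epsilon)$. Remove from it the Euler factors at the primes $p\le y$, and call the result $L^{S,y}$. There are $\asymp Q^2$ characters $\chi$ as above with conductor in $[Q,2Q]$.

The approximate functional equation has length $Q^{d/2}$. So the large sieve \cite[Chapters 5 and 7]{IK} gives
$$\frac1{Q^2}\sum_\chi\big|L^{S,y}(s_0,A^j\otimes\chi)-1\big|^2\ll y^{1-2s_0+\epsilon}+O_y\big(Q^{d(1-s_0)-2+\epsilon}+Q^{-d(s_0-1/2)+\epsilon}\big).$$
Take $y$ large, and then $Q$ large. We find a $\chi$ for which none of the $m$ factors vanishes. This contradicts (\ref{vanish}), so $\theta=0$. \qed

\end{document}
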